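\documentclass[12pt,letterpaper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{booktabs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\Sph}{\mathbb S^{d-1}}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The gap between Neumann and Dirichlet frequencies]
{A uniform gap between Neumann and Dirichlet frequencies at every threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

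\begin{abstract}
Let $\Omega\subset\R^d$, $d\geq2$, be an open set contained in a ball of
radius $R$, with Neumann eigenvalues $\mu_k$ and Dirichlet eigenvalues
$\lambda_k$. We prove that
\[
\sqrt{\mu_k}+\frac{\pi}{2R}<\sqrt{\lambda_k}
\qquad\text{for every }k\geq1,
\]
with no assumption of convexity, topology, or regularity. In dimensions two
and three we obtain a sharp form of this inequality in terms of Bessel phase
functions. The disk attains it at $k=6$ and the three-dimensional ball at
$k=10$, and no other connected Lipschitz domain attains it. As a consequence,
on any bounded open set the conjectured inequality $\mu_{k+d}\leq\lambda_k$
can fail for at most $O(K^{1/d})$ of the first $K$ indices.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$, $d\geq2$, be a nonempty bounded open set. We write
\[
0=\mu_1(\Omega)\leq\mu_2(\Omega)\leq\cdots
\qquad\text{and}\qquad
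0<\lambda_1(\Omega)\leq\lambda_2(\Omega)\leq\cdots
\]
for the min--max values of the quotient $\int_\Omega|\nabla f|^2/\int_\Omega f^2$
on $H^1(\Omega)$ and on $H^1_0(\Omega)$. The $\lambda_k$ are the Dirichlet
eigenvalues. The $\mu_k$ are the Neumann eigenvalues whenever the Neumann
spectrum is discrete, for instance on Lipschitz domains. We refer to the square
roots of these numbers as frequencies.

The inclusion $H^1_0\subset H^1$ gives $\mu_k\leq\lambda_k$, and it is an old
question how far apart the two spectra must be. Most answers take the form of a
shift of the index. After P\'olya's inequality $\mu_2<\lambda_1$
\cite{Polya1952}, Payne \cite{Payne1955} in the plane and Levine and Weinberger
\cite{LevineWeinberger1986} in all dimensions obtained
$\mu_{k+d}\leq\lambda_k$ for convex domains. Without convexity one has
$\mu_{k+1}<\lambda_k$, by the work of Friedlander \cite{Friedlander1991} and
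Filonov \cite{Filonov2005}. Convexity is expected to be unnecessary for the
full shift as well; see \cite{BenguriaLevitinParnovski2009} and
\cite[Conjecture~3.2.42]{LevitinMangoubiPolterovich2023}.

\begin{conjecture}\label{conj:shift}
If $\Omega\subset\R^d$ is a bounded connected Lipschitz domain, then
$\mu_{k+d}(\Omega)\leq\lambda_k(\Omega)$ for all $k\geq1$.
\end{conjecture}

Rohleder proved this for simply connected planar domains
\cite{Rohleder2025,Rohleder2026}. Tang and Zhang removed the topological
hypothesis at the first threshold by proving $\mu_3<\lambda_1$ on every planar
Lipschitz domain \cite{TangZhang2026}, and Filonov proved the same inequality
for $d\geq3$ \cite{Filonov2026b}. Larger shifts are known in high dimension,
for $k=1$ or for convex domains \cite{Filonov2026a}. For Lipschitz domains in
dimension $d\geq4$ there is a shift growing with $k$, with a constant depending
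on the domain \cite{SafarovFilonov2010,FreitasGama}.

An index shift does not by itself bound the distance between $\mu_k$ and
$\lambda_k$, since the intervening eigenvalues may cluster. The size to expect
comes from the two-term Weyl law. For a smooth domain whose periodic billiard
orbits have measure zero, that law gives
\begin{equation}\label{eq:weyl-gap}
\sqrt{\lambda_k}-\sqrt{\mu_k}\longrightarrow
\frac{\pi\,\omega_{d-1}|\partial\Omega|}{d\,\omega_d|\Omega|}
\qquad(k\to\infty),
\end{equation}
where $\omega_d$ is the volume of the unit ball; see
\cite{Ivrii1980,FreitasGama}. Non-asymptotic estimates that separate the two
spectra are available for sums and Riesz means
\cite{HarrellStubbe,FrankLarsonPfeiffer}. We know of no earlier bound of the
order \eqref{eq:weyl-gap} for the individual eigenvalues of a general domain.
Our main result is such a bound, valid from the first index onward and with an
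explicit constant.

\begin{theorem}\label{thm:gap}
If the open set $\Omega\subset\R^d$, $d\geq2$, is contained in a ball of radius
$R$, then
\begin{equation}\label{eq:gap}
\sqrt{\mu_k(\Omega)}+\frac{\pi}{2R}<\sqrt{\lambda_k(\Omega)}
\qquad\text{for every }k\geq1.
\end{equation}
\end{theorem}

On an interval of length $2R$ the two sides of \eqref{eq:gap} are equal for
every $k$. By \eqref{eq:weyl-gap}, the gap cannot be made to grow with $k$. In
every dimension, $\pi/2$ is the best constant for the version of
\eqref{eq:gap} restricted to a symmetry class; see Remark~\ref{rem:symmetry}.

In dimensions two and three we prove a stronger inequality, which is attained.
For $\nu\geq0$ write
\[
J_\nu(x)+iY_\nu(x)=M_\nu(x)e^{i\theta_\nu(x)},
\]
where $M_\nu>0$ and the phase $\theta_\nu$ is continuous on $[0,\infty)$, with
$\theta_\nu(0)=-\pi/2$. The phase increases to infinity, and at the $l$th
positive zero of $J_\nu$ it takes the value
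$\theta_\nu(j_{\nu,l})=(l-\frac12)\pi$.

\begin{theorem}\label{thm:phase}
Let $\Omega\subset\R^d$ be an open subset of a ball $B_R$ of radius $R$. Put
$\nu=0$ if $d=2$, and $\nu=\frac12$ if $d\geq3$. Then
\begin{equation}\label{eq:phase}
\theta_{\nu+1}\bigl(R\sqrt{\mu_k(\Omega)}\bigr)+\pi
\leq
\theta_\nu\bigl(R\sqrt{\lambda_k(\Omega)}\bigr)
\qquad\text{for every }k\geq1.
\end{equation}
For $\Omega=B_R$, equality holds at $k=1$ and $k=6$ if $d=2$, and at $k=1$ and
$k=10$ if $d=3$. If $d\in\{2,3\}$, $\Omega$ is a connected Lipschitz domain,
and equality holds for some $k$, then $\Omega=B_R$.
\end{theorem}

For $d\geq3$ the phases are elementary, and \eqref{eq:phase} reads
\[
R\sqrt{\lambda_k}-R\sqrt{\mu_k}\geq\pi-\arctan\bigl(R\sqrt{\mu_k}\bigr).
\]
The equality cases also show that the constant $\pi/2=1.570\ldots$ in
\eqref{eq:gap} cannot be replaced by $1.69$ when $d=2$, or by $1.79$ when
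$d=3$.

The gap converts into an index shift wherever the Dirichlet spectrum is not
sparse.

\begin{corollary}\label{cor:shift}
Under the hypotheses of Theorem~\ref{thm:gap}, one has $\mu_{k+p}<\lambda_k$
whenever $\sqrt{\lambda_{k+p}}-\sqrt{\lambda_k}\leq\pi/(2R)$. For all integers
$K,p\geq1$,
\begin{equation}\label{eq:exceptions}
\#\bigl\{k\leq K:\mu_{k+p}\geq\lambda_k\bigr\}
\leq\frac{2pR}{\pi}\sqrt{\lambda_K}.
\end{equation}
In particular, $\mu_{k+d}<\lambda_k$ for all but $O(K^{1/d})$ of the indices
$k\leq K$. If $p(k)$ are positive integers with $p(k)=o(k^{1-1/d})$, then
$\mu_{k+p(k)}<\lambda_k$ on a set of indices of density one.
\end{corollary}

The exponent $1-1/d$ is the one conjectured for all $k$ by Freitas and Gama
\cite{FreitasGama}. We stress that Corollary~\ref{cor:shift} does not prove
Conjecture~\ref{conj:shift}. It confines any failure to the indices that
immediately precede a large gap in the Dirichlet spectrum.

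\subsection{Proof strategy}

Let $\Omega$ lie in the unit ball, let $a=\sqrt{\lambda_k}$, and let $b$ be the
frequency paired with $a$ by equality in \eqref{eq:phase}. The arguments of
Levine--Weinberger and Filonov keep the first $k$ Dirichlet eigenfunctions and
adjoin further trial functions. We instead move the whole Dirichlet trial
space. We construct a linear map $f\mapsto w$ on the ball, independent of
$\Omega$, by solving a first-order equation along each ray from the center. It
has two properties:
\begin{gather*}
\int_{|x|<1}\bigl(|\nabla w|^2-b^2w^2\bigr)\dd x
\leq\int_{|x|<1}\bigl(|\nabla f|^2-a^2f^2\bigr)\dd x,\\
|\nabla w|\geq b|w|\quad\text{almost everywhere on }\{f=0\}.
\end{gather*}
If $f\in H^1_0(\Omega)$, then $w$ spreads outside $\Omega$. By the second
property, the part of $w$ outside $\Omega$ has a nonnegative integrand and can
be discarded. This is why the shape of $\partial\Omega$ plays no role.

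The first property has a radial part and an angular part. The radial part is an
exact identity, obtained from a Riccati system that couples the Bessel
equations at the frequencies $a$ and $b$. The angular part requires the map to
be a contraction in the variable $\log|x|$. We show that one coefficient of the
system is the reciprocal of a Bessel cross product, which is a convex function
of $|x|^2$. This reduces the contraction property to a single inequality on the
unit sphere.

Riccati equations as a means of completing squares are classical
\cite{Reid1972}, as are first-order transformations between Sturm--Liouville
problems \cite{Crum1955}. Bessel phases are a standard tool for the spectrum of
the ball; see, for example, \cite{FLPS2023}. What is new here is the
transformation between two different frequencies, its pointwise sign outside
the domain, and the contraction estimate that makes it effective in more than
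one dimension.

\subsection{Paper organization}

Section~\ref{sec:bessel} collects the estimates for Bessel phases.
Section~\ref{sec:transformation} solves the Riccati system and constructs the
transformation. Theorems~\ref{thm:gap} and~\ref{thm:phase} and
Corollary~\ref{cor:shift} are proved in Section~\ref{sec:gap}.

\section{Bessel phases and the pairing of frequencies}
\label{sec:bessel}

From now on $\nu\in\{0,\frac12\}$, and all Sobolev spaces are real. For $x>0$
define
\begin{align*}
\Phi(x)&:=x\theta_\nu'(x),
&m(x)&:=-\frac{xM_\nu'(x)}{M_\nu(x)},\\
\psi(x)&:=\theta_\nu(x)-\theta_{\nu+1}(x),
&\zeta(x)&:=\frac{xM_{\nu+1}(x)}{M_\nu(x)}.
\end{align*}
We use the Wronskian relation and Nicholson's formula
\cite[\S10.18(ii) and (10.9.30)]{DLMF}: for every order $\beta\geq0$,
\begin{equation}\label{eq:nicholson}
\theta_\beta'(x)=\frac{2}{\pi xM_\beta(x)^2},
\qquad
M_\beta(x)^2=\frac8{\pi^2}\int_0^\infty\cosh(2\beta\tau)K_0(2x\sinh\tau)\dd\tau.
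\end{equation}

\begin{lemma}\label{lem:bessel}
One has $m>0$ and $\zeta(x)>x$. The functions $\Phi$ and $\psi$ are positive
and strictly increasing, and $\psi<\pi/2$. Moreover,
\begin{gather}
\nu+m=\zeta\cos\psi,\qquad \Phi=\zeta\sin\psi,\label{eq:polar}\\
x\Phi'=2m\Phi,\qquad xm'=x^2-\nu^2+m^2-\Phi^2.\label{eq:bessel-ode}
\end{gather}
If $\nu=\frac12$, then $\Phi(x)=x$, $m=\frac12$, and $\psi(x)=\arctan x$. If
$\nu=0$ and $\eta(x):=1+1/(4x^2)$, then
\begin{equation}\label{eq:order-zero}
x\leq\Phi(x)\leq x\,\eta(x)^{1/2},
\qquad
\frac1{2\eta(x)}\leq m(x)\leq\frac12.
\end{equation}
\end{lemma}

\begin{proof}
Since $K_0$ is positive and has negative derivative, \eqref{eq:nicholson} gives
$M_\nu'<0$ and $M_{\nu+1}>M_\nu$. Hence $m>0$ and $\zeta>x$, the function
$\Phi=2/(\pi M_\nu^2)$ is increasing, and $\psi'>0$. Also $\psi(0)=0$.

Let $H_\beta=J_\beta+iY_\beta$ and $g=xH_\nu'/H_\nu=-m+i\Phi$. The recurrence
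$xH_{\nu+1}=\nu H_\nu-xH_\nu'$ says that $\zeta e^{-i\psi}=\nu-g$, which is
\eqref{eq:polar}. In particular $\cos\psi$ never vanishes, so $\psi<\pi/2$.
Bessel's equation reads $xg'+g^2=\nu^2-x^2$, and its imaginary and real parts
are \eqref{eq:bessel-ode}. The formulas for $\nu=\frac12$ follow from
$H_{1/2}(x)=-i\sqrt{2/(\pi x)}\,e^{ix}$ and \eqref{eq:polar}.

Let $\nu=0$. By \cite[(10.43.19)]{DLMF}, $\frac2\pi K_0(y)\dd y$ is a
probability measure on $(0,\infty)$ with second moment $1$. Denote its
expectation by $\E$ and put $Z=1+y^2/(4x^2)$, so that $Z\geq1$ and
$\E Z=\eta$. Substituting $y=2x\sinh\tau$ in \eqref{eq:nicholson} gives
$M_0^2=\frac4\pi\E(4x^2+y^2)^{-1/2}$. Therefore
\[
\frac{x}{\Phi}=\E Z^{-1/2},
\qquad
2m=\frac{\E Z^{-3/2}}{\E Z^{-1/2}}.
\]
Both quantities are at most $1$. Jensen's inequality gives
$\E Z^{-1/2}\geq\eta^{-1/2}$ and $\E Z^{-3/2}\geq(\E Z^{-1/2})^3$, and
\eqref{eq:order-zero} follows.
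\end{proof}

The equation
\begin{equation}\label{eq:pair}
\theta_\nu(a)=\theta_{\nu+1}(b)+\pi
\end{equation}
defines an increasing bijection $b\mapsto a$ from $[0,\infty)$ onto
$[j_{\nu,1},\infty)$. For $b>0$, \eqref{eq:polar} allows us to write it as
\begin{equation}\label{eq:pair-integral}
\int_b^a\frac{\Phi(x)}{x}\dd x=\pi-\psi(b)
=\frac\pi2+\arctan\frac{\nu+m(b)}{\Phi(b)}.
\end{equation}
In particular $a>b$. We call $(a,b)$ an \emph{admissible pair} if
\eqref{eq:pair} holds and $a\geq j_{\nu+1,1}$. For such a pair we set
\[
\eps:=a-b,\qquad q:=\frac ab,\qquad \varrho:=a^2-b^2=\eps b(q+1).
\]
Recall that $j_{1,1}=3.8317\ldots$ and $j_{3/2,1}=4.4934\ldots$.

\begin{lemma}\label{lem:pair}
Every admissible pair satisfies
\begin{align*}
b&>2,&\tfrac\pi2&<\eps<\tfrac\pi2+\tfrac14<1.821&&\text{if }\nu=0,\\
b&>\tfrac52,&\tfrac\pi2&<\eps<2&&\text{if }\nu=\tfrac12.
\end{align*}
\end{lemma}

\begin{proof}
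If $\nu=\frac12$, then \eqref{eq:pair-integral} says that
$a-b=\pi/2+\arctan(1/b)$. The value $b=\frac52$ corresponds to
$a<4.48<j_{3/2,1}$. By monotonicity an admissible pair has $b>\frac52$, and the
bounds for $\eps$ follow.

If $\nu=0$, then \eqref{eq:pair-integral} and \eqref{eq:order-zero} give
$a-b<\pi/2+1/(2b)$. The value $b=2$ therefore corresponds to
$a<3.821<j_{1,1}$. Thus an admissible pair has $b>2$ and
$\eps<\pi/2+\frac14$. For the lower bound, $\Phi(x)/x\leq1+1/(8x^2)$ shows that
the integral in \eqref{eq:pair-integral} is less than $\eps+1/(8b)$. On the
other hand,
\[
\frac{m(b)}{\Phi(b)}\geq\frac{\eta(b)^{-3/2}}{2b}>\frac1{4b},
\qquad
\arctan\frac1{4b}>\frac1{8b}.
\]
Hence $\eps>\pi/2$.
\end{proof}

\section{A Riccati system and the first-order transformation}
\label{sec:transformation}

Fix an admissible pair $(a,b)$. In this section $r=e^t\in(0,1]$, and a dot
denotes $\partial_t=r\partial_r$. We abbreviate $\Phi_a=\Phi(ar)$ and
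$m_a=m(ar)$, and likewise for $b$. Put
\[
\Theta(r):=\theta_\nu(ar)-\theta_\nu(br)>0.
\]
Since $\dot\Theta=\Phi_a-\Phi_b>0$ and $\psi$ is increasing, \eqref{eq:pair}
gives
\begin{equation}\label{eq:angle}
\Theta(r)+\psi(br)\leq\pi,
\qquad\text{with equality at }r=1.
\end{equation}
Thus $0<\Theta<\pi$, and we may define smooth functions on $(0,1]$ by
\begin{gather*}
P:=\Phi_a\cot\Theta-m_a,\qquad
Q:=\Phi_b\cot\Theta+m_b,\qquad
G:=\frac{\sqrt{\Phi_a\Phi_b}}{\sin\Theta},\\
\alpha:=P+G,\qquad\gamma:=Q+G,\qquad
\sigma:=\gamma+\alpha,\qquad D:=\gamma-\alpha=Q-P.
\end{gather*}

\begin{lemma}\label{lem:riccati}
These functions solve the system
\begin{equation}\label{eq:riccati}
\begin{aligned}
\dot P&=\nu^2-a^2r^2-P^2+G^2,\\
\dot Q&=b^2r^2-\nu^2+Q^2-G^2,\\
\dot G&=(Q-P)G.
\end{aligned}
\end{equation}
Moreover, $Q+\nu\geq0$ on $(0,1]$, with equality at $r=1$, and
\begin{equation}\label{eq:tail-rate}
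\gamma(r)+\nu>br\qquad(0<r\leq1).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:bessel-ode},
\begin{align*}
\dot P&=2m_a\Phi_a\cot\Theta-\frac{\Phi_a(\Phi_a-\Phi_b)}{\sin^2\Theta}
-\bigl(a^2r^2-\nu^2+m_a^2-\Phi_a^2\bigr),\\
\dot Q&=2m_b\Phi_b\cot\Theta-\frac{\Phi_b(\Phi_a-\Phi_b)}{\sin^2\Theta}
+\bigl(b^2r^2-\nu^2+m_b^2-\Phi_b^2\bigr),\\
\dot G/G&=m_a+m_b-(\Phi_a-\Phi_b)\cot\Theta.
\end{align*}
These reduce to \eqref{eq:riccati} because $\sin^{-2}\Theta=1+\cot^2\Theta$.

Evaluate $\zeta$ and $\psi$ at $br$. By \eqref{eq:polar} and
$\Phi_a>\Phi_b$,
\[
Q+\nu=\zeta\,\frac{\sin(\Theta+\psi)}{\sin\Theta},
\qquad
G\geq\frac{\Phi_b}{\sin\Theta}=\zeta\,\frac{\sin\psi}{\sin\Theta}.
\]
The assertions about $Q$ now follow from \eqref{eq:angle}. Since
$\sin(\Theta+\psi)$ and $\sin\psi$ are nonnegative, the subtraction formula
gives $\sin\Theta\leq\sin(\Theta+\psi)+\sin\psi$. Hence
$\gamma+\nu\geq\zeta(br)>br$.
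\end{proof}

The next lemma is the source of the contraction property.

\begin{lemma}\label{lem:contraction}
On $(0,1]$ the function $\sigma$ is positive and bounded,
$\gamma\geq\frac{11}{10}$, and
\begin{equation}\label{eq:weight}
h:=\frac{2D\sigma-\varrho r^2}{\sigma^2}>0.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: convexity.}
Regard $C:=1/G$ as a function of $s=r^2$, and let a prime denote $\partial_s$.
By \eqref{eq:nicholson},
\[
C(s)=\frac\pi2\bigl[J_\nu(br)Y_\nu(ar)-Y_\nu(br)J_\nu(ar)\bigr].
\]
Thus $C(s)=y(a,s)$, where $y(\cdot,s)$ solves the initial value problem
\[
(x\partial_x)^2y+(sx^2-\nu^2)y=0,
\qquad y(b,s)=0,\quad b\,\partial_xy(b,s)=1.
\]
By standard Sturm--Liouville theory, $C$ is an entire function of order
$\frac12$. Its zeros $s_1,s_2,\ldots$ are the Dirichlet eigenvalues of this
equation on $[b,a]$, so they are real and positive. Since $C>0$ on $(0,1]$,
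they all exceed $1$. Hadamard's theorem gives $C(s)=C(0)\prod_j(1-s/s_j)$.
Hence, on $[0,1]$,
\begin{equation}\label{eq:convex}
\frac{C'}{C}=-\sum_j\frac1{s_j-s}<0,
\qquad
\frac{C''}{C}=\sum_{i\neq j}\frac1{(s_i-s)(s_j-s)}>0.
\end{equation}

Solving the initial value problem at $s=0$ and using Lemma~\ref{lem:pair}, we
find $C(0)=\log q<\log2$ if $\nu=0$. If $\nu=\frac12$, then $q<\frac95$ and
$C(0)=q^{1/2}-q^{-1/2}<\frac35$. In both cases Lemma~\ref{lem:riccati} and
\eqref{eq:convex} give
\[
\gamma\geq G-\nu\geq\frac1{C(0)}-\nu\geq\frac{11}{10}.
\]

\emph{Step 2: reduction to $r=1$.}
From \eqref{eq:riccati} and \eqref{eq:convex} we obtain
\begin{equation}\label{eq:sigma}
D=\frac{\dot G}{G}=-\frac{2sC'}{C}>0,
\qquad
\dot\sigma=D\sigma-\varrho r^2.
\end{equation}
It follows that $(\sigma C)'=-\varrho C/2$. In particular $\sigma$ is bounded.
Define
\[
\mathcal E:=\frac{C}{2D}\bigl(2D\sigma-\varrho s\bigr)
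=\sigma C+\frac{\varrho C^2}{4C'}.
\]
Then
\[
\mathcal E'=-\frac{\varrho C}{2}+\frac{\varrho C}{2}
-\frac{\varrho C^2C''}{4(C')^2}<0.
\]
It is therefore enough to prove that
\begin{equation}\label{eq:endpoint}
2D\sigma>\eps b(q+1)\qquad\text{at }r=1.
\end{equation}
Indeed, this gives $2D\sigma>\varrho r^2$ on all of $(0,1]$, and so also
$\sigma>0$.

\emph{Step 3: the endpoint.}
At $r=1$ we have $\Theta=\pi-\psi(b)$. By \eqref{eq:polar},
\[
Q=-\nu,\qquad
P=-\frac{\Phi(a)}{\Phi(b)}\bigl(\nu+m(b)\bigr)-m(a),\qquad
G=\frac{\sqrt{\Phi(a)\Phi(b)}}{\sin\psi(b)}.
\]

Let $\nu=\frac12$. Then $D=q$, $G^2=q(1+b^2)$, and $\sigma=2G-q-1$. Since
$\eps<2$ and $q>1$,
\[
4G^2=4ab+4q>4ab+\eps^2=b^2(q+1)^2.
\]
Hence $\sigma>(q+1)(b-1)$, and it remains to check that $2q(b-1)>\eps b$. After
multiplication by $b$, the difference of the two sides is
\[
2b(b-1)-\eps(b^2-2b+2)>2b-4>0.
\]

Let $\nu=0$. Then $D=m(b)\Phi(a)/\Phi(b)+m(a)$, $\sigma=2G-D$, and
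$G\geq b\sqrt q$. By \eqref{eq:bessel-ode} and $m\leq\frac12$, the function
$\Phi(x)/x$ is nonincreasing, so $\Phi(a)/\Phi(b)\leq q$. Together with
\eqref{eq:order-zero} and $\eta(a)<\eta(b)<\frac{17}{16}$, this gives
\[
\kappa(q+1)\leq2D\leq q+1,
\qquad
\kappa:=\Bigl(\frac{16}{17}\Bigr)^{3/2}>0.913.
\]
Since $q=1+\eps/b<1.911$, we have $2/(1+\sqrt q)>0.83$. Using $b>2$, we get
\begin{align*}
\frac\sigma b\geq2\sqrt q-\frac{q+1}{2b}
&=2+\frac{2\eps}{b(1+\sqrt q)}-\frac1b-\frac{\eps}{2b^2}\\
&\geq2+\frac{0.58\,\eps-1}{b}
\geq\min\{2,\ 1.5+0.29\,\eps\}.
\end{align*}
Because $\eps<1.821$, both $2\kappa>1.826$ and
$\kappa(1.5+0.29\,\eps)>1.369+0.264\,\eps$ exceed $\eps$. Thus
$2D\sigma\geq\kappa(q+1)\sigma>\eps b(q+1)$, which is \eqref{eq:endpoint}.
\end{proof}

We now pass to the unit ball $\B\subset\R^d$, with $\nu$ chosen as in
Theorem~\ref{thm:phase}. Set $n:=d/2-1$, so that $n\geq\nu$. Write $x=r\xi$
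with $\xi\in\Sph$, and let $\nabla_\xi$ be the gradient on the sphere. For
$c\geq0$ and a measurable set $U\subset\B$, define
\[
\mathfrak t_c[f;U]:=\int_U\bigl(|\nabla f|^2-c^2f^2\bigr)\dd x.
\]

\begin{proposition}\label{prop:transformation}
There is a bounded linear operator $T:H^1_0(\B)\to H^1(\B)$, commuting with the
action of $O(d)$, such that $w=Tf$ satisfies
\begin{equation}\label{eq:first-order}
r\partial_r(f+w)=(\alpha-n)f-(\gamma+n)w
\qquad\text{a.e. in }\B
\end{equation}
and
\begin{equation}\label{eq:energy}
\mathfrak t_b[w;\B]
+\int_\B\frac{h(r)}{r^2}\,\bigl|\nabla_\xi(f+w)\bigr|^2\dd x
\leq\mathfrak t_a[f;\B].
\end{equation}
\end{proposition}

\begin{proof}
First let $f\in C_c^\infty(\B\setminus\{0\})$, and set
$u(t,\xi):=r^nf(r\xi)$ for $t\leq0$. Let $S$ be the solution of
\begin{equation}\label{eq:S}
\dot S+\gamma S=\sigma u
\end{equation}
that vanishes for all sufficiently negative $t$. Define $v:=S-u$ and
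$Tf=w:=r^{-n}v$. Then $w$ is smooth on $\overline\B$ and vanishes near the
origin. Equation \eqref{eq:S} is the same as
\begin{equation}\label{eq:uv}
\dot u+\dot v=\alpha u-\gamma v,
\end{equation}
and this is \eqref{eq:first-order}.

\emph{The radial identity.}
Expanding the right-hand side and using \eqref{eq:riccati}, one finds that any
two smooth functions $u,v$ satisfy
\begin{multline*}
\bigl[\dot u^2+(\nu^2-a^2r^2)u^2\bigr]
-\bigl[\dot v^2+(\nu^2-b^2r^2)v^2\bigr]\\
=\partial_t\bigl(Pu^2-2Guv+Qv^2\bigr)
+(\dot u-Pu+Gv)^2-(\dot v+Qv-Gu)^2.
\end{multline*}
By \eqref{eq:uv}, the two expressions being squared add up to zero, so their
squares cancel. At $t=0$ we have $u=0$ and $Q=-\nu$. Hence, for each $\xi$,
\begin{multline}\label{eq:radial}
\int_{-\infty}^0\bigl[\dot u^2+(\nu^2-a^2r^2)u^2\bigr]\dd t
-\int_{-\infty}^0\bigl[\dot v^2+(\nu^2-b^2r^2)v^2\bigr]\dd t\\
=-\nu\,v(0,\xi)^2.
\end{multline}

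\emph{The contraction.}
Equation \eqref{eq:uv} can also be written as $\sigma(u-v)=2\dot S+DS$.
Multiplying by $S/\sigma$ and using \eqref{eq:sigma}, we obtain
\[
u^2-v^2=\partial_t\Bigl(\frac{S^2}{\sigma}\Bigr)
+\frac{\dot\sigma+D\sigma}{\sigma^2}S^2
=\partial_t\Bigl(\frac{S^2}{\sigma}\Bigr)+hS^2.
\]
The coefficients of \eqref{eq:uv} do not depend on $\xi$, so the same
computation applies to the components of $\nabla_\xi u$ and $\nabla_\xi v$. By
Lemma~\ref{lem:contraction},
\begin{equation}\label{eq:angular}
\begin{gathered}
\int_{-\infty}^0(u^2-v^2)\dd t\geq0,\\
\int_{-\infty}^0\bigl(|\nabla_\xi u|^2-|\nabla_\xi v|^2\bigr)\dd t
\geq\int_{-\infty}^0h\,|\nabla_\xi S|^2\dd t.
\end{gathered}
\end{equation}

\emph{The energy inequality.}
We have $\mathrm dx=r^{2n+2}\dd t\dd\xi$ and
$r^{2n+2}|\nabla w|^2=(\dot v-nv)^2+|\nabla_\xi v|^2$. Therefore
\[
\mathfrak t_b[w;\B]
=\int_{\Sph}\biggl(\int_{-\infty}^0
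\bigl[\dot v^2+(n^2-b^2r^2)v^2+|\nabla_\xi v|^2\bigr]\dd t
-n\,v(0,\xi)^2\biggr)\dd\xi.
\]
The same formula holds for $\mathfrak t_a[f;\B]$, with $u$ and $a$ in place of
$v$ and $b$ and with no boundary term. Subtracting and using
\eqref{eq:radial}, we get
\begin{multline*}
\mathfrak t_a[f;\B]-\mathfrak t_b[w;\B]
=(n-\nu)\int_{\Sph}v(0,\xi)^2\dd\xi\\
+\int_{\Sph}\int_{-\infty}^0
\bigl[(n^2-\nu^2)(u^2-v^2)+|\nabla_\xi u|^2-|\nabla_\xi v|^2\bigr]\dd t\dd\xi.
\end{multline*}
Since $n\geq\nu\geq0$, \eqref{eq:angular} gives \eqref{eq:energy}.

\emph{Extension.}
The norm of $f$ in $L^2(\B)$ equals the norm of $ru$ in
$L^2(\mathrm dt\dd\xi)$, and similarly for $f+w$ and $rS$. By \eqref{eq:S},
\[
\partial_t(rS)+(\gamma-1)\,rS=\sigma\,ru,
\qquad \gamma-1\geq\tfrac1{10}.
\]
Young's convolution inequality yields
$\|f+w\|_{L^2}\leq10(\sup\sigma)\|f\|_{L^2}$. By \eqref{eq:energy}, also
$\|\nabla w\|_{L^2}^2\leq\|\nabla f\|_{L^2}^2+b^2\|w\|_{L^2}^2$. Thus $T$ is
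bounded in the $H^1$ norm. Since $d\geq2$, the space
$C_c^\infty(\B\setminus\{0\})$ is dense in $H^1_0(\B)$, and $T$ extends by
continuity. Equation \eqref{eq:first-order} passes to the limit in $L^2$ away
from the origin, and \eqref{eq:energy} passes to the limit by Fatou's lemma.
All coefficients are radial, so $T$ commutes with $O(d)$.
\end{proof}

\section{The frequency gap and the index shift}
\label{sec:gap}

After a translation and a dilation, we may assume that $B_R=\B$. We regard
$H^1_0(\Omega)$ as a subspace of $H^1_0(\B)$ through extension by zero.

\begin{lemma}\label{lem:restriction}
Let $\Omega\subset\B$ be open, and let $(a,b)$ be an admissible pair. The map
$f\mapsto(Tf)|_\Omega$ is injective from $H^1_0(\Omega)$ to $H^1(\Omega)$, and
\begin{equation}\label{eq:restriction}
\mathfrak t_b[Tf;\Omega]\leq\mathfrak t_a[f;\Omega].
\end{equation}
If equality holds in \eqref{eq:restriction}, then $Tf$ is radial and vanishes
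almost everywhere on $\B\setminus\Omega$.
\end{lemma}

\begin{proof}
Let $w=Tf$. Both $f$ and $\nabla f$ vanish almost everywhere on
$\B\setminus\Omega$. There \eqref{eq:first-order} reduces to
$r\partial_rw=-(\gamma+n)w$, and so
\begin{equation}\label{eq:exterior}
\mathfrak t_b[w;\B\setminus\Omega]
\geq\int_{\B\setminus\Omega}
\Bigl(\frac{(\gamma+n)^2}{r^2}-b^2\Bigr)w^2\dd x.
\end{equation}
The weight on the right is strictly positive by \eqref{eq:tail-rate}. Hence
\eqref{eq:restriction} follows from \eqref{eq:energy}.

In the case of equality, \eqref{eq:exterior} forces $w=0$ almost everywhere on
$\B\setminus\Omega$, while \eqref{eq:energy} and \eqref{eq:weight} force $f+w$
to be radial. By \eqref{eq:first-order},
$\sigma f=(r\partial_r+\gamma+n)(f+w)$. So $f$ is radial, and therefore so is
$w$.

Finally, suppose that $w=0$ on $\Omega$. Then \eqref{eq:first-order} gives
$r\partial_rf=(\alpha-n)f$ almost everywhere on $\Omega$, and this equation
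holds trivially on $\B\setminus\Omega$. On almost every ray, $f$ is locally
absolutely continuous in $r\in(0,1]$ and vanishes at $r=1$. Hence $f=0$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:phase}]
For $k=1$ we have $\mu_1=0$, and \eqref{eq:phase} says that
$\sqrt{\lambda_1}\geq j_{\nu,1}$. This follows from domain monotonicity,
because $\sqrt{\lambda_1(\B)}=j_{n,1}\geq j_{\nu,1}$.

Let $k\geq2$, put $a:=\sqrt{\lambda_k(\Omega)}$, and define $b$ by
\eqref{eq:pair}. The pair is admissible, since
\[
a\geq\sqrt{\lambda_2(\B)}=j_{n+1,1}\geq j_{\nu+1,1}.
\]
Let $V$ be the span of the first $k$ Dirichlet eigenfunctions of $\Omega$, so
that $\mathfrak t_a[\,\cdot\,;\Omega]\leq0$ on $V$. By
Lemma~\ref{lem:restriction}, the space $W:=(TV)|_\Omega$ has dimension $k$, and
$\mathfrak t_b[\,\cdot\,;\Omega]\leq0$ on $W$. The min--max principle gives
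\begin{equation}\label{eq:mu-b}
\sqrt{\mu_k(\Omega)}\leq b.
\end{equation}
As $\theta_{\nu+1}$ is increasing, this is \eqref{eq:phase}.

The lowest frequencies of the unit ball are as follows, with multiplicities
greater than one in parentheses.
\begin{center}
\begin{tabular}{llccccc}
\toprule
$d=2$&Dirichlet&$j_{0,1}$&$3.832\,(2)$&$5.136\,(2)$&$j_{0,2}\approx5.520$&$6.380\,(2)$\\
&Neumann&$0$&$1.841\,(2)$&$3.054\,(2)$&$j_{1,1}\approx3.832$&$4.201\,(2)$\\
\midrule
$d=3$&Dirichlet&$\pi$&$4.493\,(3)$&$5.763\,(5)$&$j_{1/2,2}=2\pi$&$6.988\,(7)$\\
&Neumann&$0$&$2.082\,(3)$&$3.342\,(5)$&$j_{3/2,1}\approx4.493$&$4.514\,(7)$\\
\bottomrule
\end{tabular}
\end{center}
At $k=1$ both sides of \eqref{eq:phase} equal $\pi/2$. For $(d,k)=(2,6)$ and
$(d,k)=(3,10)$ we have $\sqrt{\lambda_k}=j_{\nu,2}$ and
$\sqrt{\mu_k}=j_{\nu+1,1}$, so both sides equal $3\pi/2$.

Now let $d\in\{2,3\}$, let $\Omega$ be a connected Lipschitz domain, and assume
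that equality holds in \eqref{eq:phase}. We will use the fact that two
Lipschitz domains which agree up to a null set are equal. If $k=1$, then
$\lambda_1(\Omega)=\lambda_1(\B)$. The first eigenfunction of $\Omega$,
extended by zero, is then a first eigenfunction of $\B$, which has no zeros in
$\B$. Hence $\Omega=\B$.

If $k\geq2$, then $\mu_k=b^2$. Choose $0\neq f\in V$ such that the restriction
of $w=Tf$ to $\Omega$ is orthogonal to the first $k-1$ Neumann eigenfunctions.
Then
\[
0\leq\mathfrak t_b[w;\Omega]\leq\mathfrak t_a[f;\Omega]\leq0.
\]
It follows that $w|_\Omega$ is a Neumann eigenfunction with eigenvalue $b^2$.
By Lemma~\ref{lem:restriction}, $w$ is radial and vanishes almost everywhere on
$\B\setminus\Omega$. Since $w$ is real analytic and nontrivial in $\Omega$, the
domain agrees up to a null set with the rotation-invariant set $\{w\neq0\}$.
Thus $\Omega$ is a ball or a spherical shell centered at the origin.

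If $\Omega\neq\B$, then $\partial\Omega$ contains a sphere of radius
$r_0\in(0,1)$. The radial function $w\in H^1(\B)$ is continuous across this
sphere and vanishes on one side of it, so $w(r_0)=0$. The Neumann condition
gives $w'(r_0)=0$ from within $\Omega$. Uniqueness for the radial equation then
gives $w|_\Omega=0$, which contradicts the injectivity in
Lemma~\ref{lem:restriction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
For $k=1$ we have $\sqrt{\lambda_1}\geq j_{0,1}>\pi/2$. For $k\geq2$,
\eqref{eq:mu-b} and Lemma~\ref{lem:pair} give
$\sqrt{\lambda_k}-\sqrt{\mu_k}\geq a-b>\pi/2$.
\end{proof}

\begin{remark}\label{rem:symmetry}
Suppose that $\Omega\subset\B$ is invariant under a subgroup
$\Gamma\subset O(d)$. Since $T$ commutes with $\Gamma$, the same proof gives
\eqref{eq:gap} and \eqref{eq:phase} for the eigenvalues on $\Gamma$-invariant
functions. For $\Omega=\B$ and $\Gamma=O(d)$, the gap at index $k\geq2$ is
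$j_{n,k}-j_{n+1,k-1}$. This tends to $\pi/2$ by McMahon's expansion
\cite[(10.21.19)]{DLMF}. Hence the constant in this version of \eqref{eq:gap}
is optimal in every dimension.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:shift}]
Put $\delta:=\pi/(2R)$. If $\mu_{k+p}\geq\lambda_k$, then
Theorem~\ref{thm:gap} at the index $k+p$ gives
\begin{equation}\label{eq:large-gap}
\sqrt{\lambda_{k+p}}>\sqrt{\lambda_k}+\delta.
\end{equation}
This proves the first assertion.

Let $k_1<\cdots<k_l\leq K$ be indices in one residue class modulo $p$, each
satisfying $\mu_{k+p}\geq\lambda_k$. Then $\sqrt{\lambda_{k_1}}>\delta$. Since
$k_{i+1}\geq k_i+p$, \eqref{eq:large-gap} gives
$\sqrt{\lambda_{k_{i+1}}}>\sqrt{\lambda_{k_i}}+\delta$. Hence
$l\delta<\sqrt{\lambda_K}$, and summing over the $p$ residue classes proves
\eqref{eq:exceptions}.

Comparison with a cube contained in $\Omega$ gives
$\sqrt{\lambda_K}=O(K^{1/d})$. The last two assertions follow from
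\eqref{eq:exceptions}, applied with $p=d$ and with
$p=\max_{k\leq K}p(k)=o(K^{1-1/d})$.
\end{proof}

\section*{Statement on AI usage}

The results, proofs, and text of this paper were produced by an AI system,
starting from the question studied in \cite{TangZhang2026}. No machine
computation is used in the proofs. The only numerical inputs are standard
values of low zeros of Bessel functions and their derivatives.

\begin{thebibliography}{99}
\small
\raggedright

\bibitem{BenguriaLevitinParnovski2009}
R.~Benguria, M.~Levitin, and L.~Parnovski,
\emph{Fourier transform, null variety, and Laplacian's eigenvalues},
J. Funct. Anal. \textbf{257} (2009), no.~7, 2088--2123.

\bibitem{Crum1955}
M.~M. Crum,
\emph{Associated Sturm--Liouville systems},
Quart. J. Math. Oxford Ser.~(2) \textbf{6} (1955), 121--127.

\bibitem{Filonov2005}
N.~Filonov,
\emph{On an inequality between Dirichlet and Neumann eigenvalues for the
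Laplace operator},
St. Petersburg Math. J. \textbf{16} (2005), no.~2, 413--416.

\bibitem{Filonov2026a}
N.~Filonov,
\emph{Inequalities between Dirichlet and Neumann eigenvalues in large
dimensions},
preprint, arXiv:2606.30120 (2026).

\bibitem{Filonov2026b}
N.~Filonov,
\emph{On the inequality $\mu_3<\lambda_1$ for the eigenvalues of the Laplace
operator},
preprint, arXiv:2610.13180 (2026).

\bibitem{FLPS2023}
N.~Filonov, M.~Levitin, I.~Polterovich, and D.~A. Sher,
\emph{P\'olya's conjecture for Euclidean balls},
Invent. Math. \textbf{234} (2023), 129--169.

\bibitem{FrankLarsonPfeiffer}
R.~L. Frank, S.~Larson, and P.~Pfeiffer,
\emph{Improved semiclassical eigenvalue estimates for the Laplacian and the
Landau Hamiltonian},
arXiv:2502.02388 (2025).

\bibitem{FreitasGama}
P.~Freitas and M.~Gama,
\emph{On the (growing) gap between Dirichlet and Neumann eigenvalues},
Indiana Univ. Math. J., to appear; arXiv:2405.18079.

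\bibitem{Friedlander1991}
L.~Friedlander,
\emph{Some inequalities between Dirichlet and Neumann eigenvalues},
Arch. Ration. Mech. Anal. \textbf{116} (1991), no.~2, 153--160.

\bibitem{HarrellStubbe}
E.~M. Harrell II and J.~Stubbe,
\emph{Two-term, asymptotically sharp estimates for eigenvalue means of the
Laplacian},
arXiv:1607.02207 (2016).

\bibitem{Ivrii1980}
V.~Ya. Ivrii,
\emph{Second term of the spectral asymptotic expansion of the
Laplace--Beltrami operator on manifolds with boundary},
Funct. Anal. Appl. \textbf{14} (1980), no.~2, 98--106.

\bibitem{LevineWeinberger1986}
H.~A. Levine and H.~F. Weinberger,
\emph{Inequalities between Dirichlet and Neumann eigenvalues},
Arch. Ration. Mech. Anal. \textbf{94} (1986), no.~3, 193--208.

\bibitem{LevitinMangoubiPolterovich2023}
M.~Levitin, D.~Mangoubi, and I.~Polterovich,
\emph{Topics in Spectral Geometry},
Graduate Studies in Mathematics, vol.~237,
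American Mathematical Society, Providence, RI, 2023.

\bibitem{DLMF}
NIST Digital Library of Mathematical Functions,
F.~W.~J. Olver et al., eds., \url{https://dlmf.nist.gov/}.

\bibitem{Payne1955}
L.~E. Payne,
\emph{Inequalities for eigenvalues of membranes and plates},
J. Ration. Mech. Anal. \textbf{4} (1955), 517--529.

\bibitem{Polya1952}
G.~P\'olya,
\emph{Remarks on the foregoing paper},
J. Math. Phys. \textbf{31} (1952), 55--57.

\bibitem{Reid1972}
W.~T. Reid,
\emph{Riccati Differential Equations},
Academic Press, New York, 1972.

\bibitem{Rohleder2025}
J.~Rohleder,
\emph{Inequalities between Neumann and Dirichlet Laplacian eigenvalues on
planar domains},
Math. Ann. \textbf{392} (2025), no.~4, 5553--5571.

\bibitem{Rohleder2026}
J.~Rohleder,
\emph{A strict Neumann--Dirichlet eigenvalue inequality on planar domains},
preprint, arXiv:2611.31134 (2026).

\bibitem{SafarovFilonov2010}
Y.~G. Safarov and N.~D. Filonov,
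\emph{Asymptotic estimates of the difference between the Dirichlet and Neumann
counting functions},
Funct. Anal. Appl. \textbf{44} (2010), no.~4, 286--294.

\bibitem{TangZhang2026}
Q.~Tang and H.~Zhang,
\emph{Neumann--Dirichlet eigenvalue comparison at the first Dirichlet
threshold in the plane},
preprint, arXiv:2609.05893 (2026).

\end{thebibliography}
\end{document}
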